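\documentclass[12pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mp}{\mathbb{M}_+}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
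\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\weakto}{\rightharpoonup}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newenvironment{altproof}[1]
{\noindent{\em Proof of {#1}}.}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}

\begin{document}

\title{Nonunique minimizers in nonlinear elasticity\\
near an infinite well}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider absolute minimizers of the elastic energy
\[
 I(y)=\int_\Om W(\nabla y)\,dx,\qquad y=g\ \text{ on }\pa\Om,
\]
where $W$ is strictly polyconvex, $W(F)\to\infty$ as $\det F\to0$, and $g$ is
a smooth orientation preserving embedding. We show that the minimizer need not
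be unique, even if $\Om$ is convex. For every material in a class containing
the compressible Mooney--Rivlin materials, uniqueness fails on every smooth
body in $\R^3$. The planar analogue, which includes the neo-Hookean materials,
holds on a convex body in $\R^2$. For suitable frame-indifferent $W$ we obtain,
on every smooth body in $\R^3$, two absolute minimizers which are both smooth
embeddings, and on an ellipsoid a circle of them. The proofs regard
incompressibility as an infinite well and continue a prescribed unstable
solution of this singular limit to wells of finite depth.
\end{abstract}

{\bf Keywords}: nonlinear elasticity, polyconvexity, uniqueness of minimizers,
symmetry breaking, incompressible limit, singular continuation\\

{\bf AMS subject classification}: 74B20, 74G35, 49J45, 35B25, 58E05

\section{Introduction}\label{sec:intro}
The stored energy of an incompressible elastic material is an infinite well: it
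equals $+\infty$ unless the deformation gradient has determinant $1$. Many
exact solutions are known for this idealization, and very few for compressible
materials. In this paper we use the infinite well in order to decide a question
about compressible materials.\\

A homogeneous body $\Om\subset\R^N$, $N\in\{2,3\}$, whose whole boundary is held
in a prescribed position $g$ leads to the problem
\begin{equation}\label{eq:P}
 \text{minimize}\quad I(y)=\int_\Om W(\nabla y)\,dx
 \quad\text{among all }y\in g+H^1_0(\Om,\R^N).\tag{$P$}
\end{equation}
For polyconvex and coercive $W$ a minimizer exists by Ball's theorem
\cite{ball77}. Frame indifference and the blow-up of $W$ at $\det F=0$ exclude
convexity, so there is no obvious reason for uniqueness. On the other hand, the
familiar examples of buckling depend on a free part of the boundary. Our
question is: can a homogeneous, strictly polyconvex body without holes, clamped
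along its whole boundary, have more than one state of least energy?\\

The answer is yes, and in $\R^3$ this happens for bodies of any shape made of
standard materials. We follow the approach which Bartsch and Parnet \cite{bp}
developed for Schr\"odinger equations with a deep potential well. They do not
solve the finite well problem first and then pass to the limit. They prescribe
a solution of the infinite well problem and continue it, using local estimates
which are uniform in the depth $\la$ of the well. Here the finite well problem
is, up to small terms,
\begin{equation}\label{eq:Sla}
 \dv\big(\nabla y+\la h'(\det\nabla y)\cof\nabla y\big)=0,\tag{$S_\la$}
\end{equation}
where $h$ is convex with its minimum at $1$, and the singular limit is
\begin{equation}\label{eq:Sinf}
 \dv\big(\nabla u+p\cof\nabla u\big)=0,\qquad \det\nabla u=1.\tag{$S_\infty$}
\end{equation}
We prescribe an \emph{unstable} solution of \eqref{eq:Sinf}. Its continuation
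is of course not a minimizer. A degree argument shows, however, that it would
have to be one if minimizers were always unique.\\

Section~\ref{sec:results} contains the results on \eqref{eq:P} and a comparison
with earlier work. In Section~\ref{sec:setting} we set up the singular limit
and state three general theorems. The solutions of \eqref{eq:Sinf} to which
they will be applied are constructed in Section~\ref{sec:limit}. The remaining
proofs occupy Sections~\ref{sec:cont}--\ref{sec:smooth}.

\section{Clamped bodies with several minimizers}\label{sec:results}
A \emph{body} is a bounded domain with $C^\infty$ boundary. A
\emph{deformation} of a body $\Om$ is a $C^\infty$ embedding
$y:\overline\Om\to\R^N$ with $\det\nabla y>0$. Let $\Mp$ be the set of
$N\times N$ matrices with positive determinant. We always assume
$W\in C^\infty(\Mp)$ and put $W=\infty$ outside $\Mp$. The minors of $F$ are
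collected in $m(F)=(F,\det F)$ if $N=2$, and in $m(F)=(F,\cof F,\det F)$ if
$N=3$. The last variable is denoted by $J$. The following conditions will be
used.
\begin{itemize}
\item[$(W_1)$] $W(F)=G(m(F))$, where $G$ is smooth on the half space $\{J>0\}$,
 tends to $\infty$ at each of its boundary points, and satisfies
 $D^2G\ge c\,\mathrm{id}$ for some $c>0$.
\item[$(W_2)$] There is $C>0$ such that $|W(BF)|\le C(1+|W(F)|)$ for all
 $F\in\Mp$ and all $B$ in a neighborhood of the identity matrix.
\item[$(W_3)$] $W(F)=\frac\mu2|F|^2+K(F)+h(\det F)$ with $\mu>0$ and smooth
 $K,h$. Here $s^{-2}K(s\,\cdot)\to0$ in $C^\infty_{loc}(\Mp)$ as $s\to0^+$,
 $h''>0$, $h(0^+)=\infty$, and
 \[
  |h^{(k)}(J)|\le C_kJ^{2-k}h''(J)\quad\text{for }0<J\le1,\ k\ge3.
 \]
\end{itemize}
Condition $(W_1)$ is uniform strict polyconvexity, and $(W_2)$ is a growth
condition of the kind used in \cite{ball02}. All three conditions hold for the
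compressible Mooney--Rivlin energies
\begin{equation}\label{eq:MR}
 W(F)=a|F|^2+b|\cof F|^2+c(\det F)^2-d\log\det F
\end{equation}
with arbitrary $a,b,c,d>0$; cf.\ \cite[Chapter 4]{ciarlet}. If $N=2$ then
$|\cof F|=|F|$, and \eqref{eq:MR} is the compressible neo-Hookean energy. We
write $\cM(g)$ for the set of solutions of \eqref{eq:P}.

\begin{Thm}\label{thm:all}
Assume $(W_1)$--$(W_3)$.

{\rm a)} If $N=3$, then every body $\Om$ has a deformation $g$ such that
$\cM(g)$ contains at least two elements, one of which is a deformation.

{\rm b)} If $N=2$, the same holds for a convex body $\Om$ which does not depend
on $W$.
\end{Thm}

No material constant has to be large in Theorem~\ref{thm:all}. The well is made
deep by the boundary values, which compress the body. The theorem leaves open
whether the second minimizer is smooth. We can prove this for materials which
stiffen beyond a certain stretch. Let us call $W$ \emph{natural} if it
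satisfies $(W_1)$, $(W_2)$, is frame-indifferent, and attains its minimum
precisely on $SO(3)$. We denote the rotation about the $x_3$-axis through the
angle $\vt$ by $R_\vt$. Recall that $W$ is \emph{isotropic} if $W(FR)=W(F)$ for
all $R\in SO(3)$, and \emph{transversely isotropic} if this holds for all
$R=R_\vt$.

\begin{Thm}\label{thm:smooth}
{\rm a)} For every body $\Om\subset\R^3$ there exist a natural, transversely
isotropic $W$ and a deformation $g$ such that $\cM(g)$ contains two different
deformations.

{\rm b)} There is a body, with closure diffeomorphic to the closed ball, for
which the same holds with a natural isotropic $W$.
\end{Thm}

The number of smooth minimizers need not even be finite. A map $y$ is
\emph{axisymmetric} if $y(R_\vt x)=R_\vt y(x)$ for all $\vt$.

\begin{Thm}\label{thm:circle}
Let $\Om=\{x_1^2+x_2^2+x_3^2/\ell^2<1\}$ with $\ell$ large. There exist a
natural, transversely isotropic $W$ and an axisymmetric deformation $g$ such
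that every $v\in\cM(g)$ is a deformation and none is axisymmetric. In
particular, $\cM(g)$ contains the circle
$\{R_\vt\circ v\circ R_{-\vt}:\vt\in\R\}$.
\end{Thm}

\begin{Rem}
The substitution $x_3\mapsto\ell x_3$ transfers Theorem~\ref{thm:circle} to the
round ball. All properties of $W$ are preserved, except that the reference
configuration is no longer stress free.
\end{Rem}

In the plane we do not obtain two smooth minimizers, but we do obtain two
smooth equilibria.

\begin{Thm}\label{thm:plane}
Let $N=2$, assume $(W_3)$, and let $\Om$ be the convex body from
Theorem~\ref{thm:all}. Then there are two different deformations of $\Om$ which
agree on $\pa\Om$ and solve $\dv DW(\nabla y)=0$.
\end{Thm}

We do not know whether the planar results hold on the round disc.\\

Uniqueness for the pure displacement problem has a long history. John
\cite{john} proved it for equilibria with small strain; see also \cite{spsp}.
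Knops and Stuart \cite{ks} proved it for smooth equilibria with affine boundary
values on star-shaped domains. For minimizers, Zhang \cite{zhang} treated small
data. Sivaloganathan and Spector \cite{ss}, Ghoussoub, Kim, Lavenant and Palmer
\cite{gklp}, and Dengler and Bevan \cite{db} showed that an equilibrium is the
only minimizer if its pressure satisfies a smallness or a semiconvexity
condition. By Theorem~\ref{thm:all}, a restriction on the data is needed for
each of the materials \eqref{eq:MR} and each body in $\R^3$.\\

In the other direction, an annulus carries infinitely many equilibria with the
boundary values of the identity \cite{ps}. The identity is nevertheless the
only minimizer, so multiplicity of equilibria for given data does not imply
multiplicity of minimizers. Bevan and Deane \cite{bd} found pairs of stationary
points of equal energy for $x$-dependent integrands; their minimality is
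mentioned as an open question in \cite{db}. The result closest to ours is due
to Spadaro \cite{spadaro}, who derived from minimal surfaces strictly
polyconvex functionals on the disc with two analytic minimizers. His integrands
are finite everywhere, and his examples lie outside the class of orientation
preserving embeddings, which is the one relevant to elasticity. Ball
\cite[Problem~8]{ball02} asked whether, for homogeneous strictly polyconvex
bodies homeomorphic to a ball, even the smooth equilibria are unique. Our
theorems show that the much weaker uniqueness of smooth absolute minimizers
already fails, and Theorem~\ref{thm:plane} answers the planar version of his
question.

\section{Equilibria near the incompressible limit}\label{sec:setting}
We fix $\al\in(0,1)$. H\"older spaces on a body $U$ are understood up to the
boundary, and $C^{2,\al}_0(U)$ consists of the maps vanishing on $\pa U$. The
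$L^2$-norm is written $\|\cdot\|$. We set
\[
 \cE(y)=-\dv DW(\nabla y),\qquad \cL_y=D\cE(y).
\]
$W$ is \emph{strongly elliptic along $y$} if
$D^2W(\nabla y)[a\otimes b,a\otimes b]\ge c|a|^2|b|^2$ with $c>0$. This always
holds under $(W_1)$. In that case Schauder theory \cite{adn} shows that
$\cL_y:C^{2,\al}_0\to C^\al$ is Fredholm of index $0$, its range being the
$L^2$-orthogonal complement of its kernel. Moreover, $C^{2,\al}$ solutions of
$\cE(y)=0$ are smooth in the interior, and up to the boundary if their boundary
values are smooth. We also recall that the embeddings of $\overline U$ form an
open subset of $C^1$.\\

An orientation preserving embedding $y\in C^{2,\al}(U)$ is called a
\emph{regular equilibrium} on $U$ if $\cE(y)=0$, if $W$ is strongly elliptic
along $y$, and if
\[
 \cL_y:C^{2,\al}(U)\to C^\al(U)\quad\text{is onto.}
\]
No boundary condition is imposed here, so $y$ may well be degenerate for the
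Dirichlet problem. We say that $y$ is \emph{unstable} in an open set
$V\subset U$ if $\int D^2W(\nabla y)[\nabla w,\nabla w]<0$ for some
$w\in H^1_0(V)$.\\

Now consider energies
\begin{equation}\label{eq:Wn}
 W_n(F)=\tfrac12|F|^2+K_n(F)+\la_nh_n(\det F)
\end{equation}
subject to the following hypotheses.
\begin{itemize}
\item[$(H_1)$] $\la_n\to\infty$, and $K_n\to0$ in $C^\infty_{loc}(\Mp)$.
\item[$(H_2)$] $h_n(1)=h_n'(1)=0$, the sequence $(h_n)$ is bounded in
 $C^k([\frac12,2])$ for every $k$, and $h_n''\ge c>0$ on $[\frac12,2]$.
\end{itemize}
A \emph{limit solution} on a domain $\cO\subset\R^N$ is an injective real
analytic map $u:\cO\to\R^N$ with
\[
 \det\nabla u=1,\qquad\Delta u=(\nabla P)\circ u,
\]
for some analytic function $P$ on $u(\cO)$. Then \eqref{eq:Sinf} holds with
$p=-P\circ u$. For open $V\Subset\cO$ we define
\[
\begin{aligned}
 E_\infty(V)&=\{w\in H^1_0(V):\ \cof\nabla u:\nabla w=0\},\\
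 Q(w)&=\int_V|\nabla w|^2+p\,D^2\!\det(\nabla u)[\nabla w,\nabla w]\,dx .
\end{aligned}
\]
We call $u$ \emph{unstable} in $V$ if $Q$ takes a negative value on
$E_\infty(V)$. The elements of $E_\infty(V)$ are the maps $w=X\circ u$ with
$X\in H^1_0(u(V))$ and $\dv X=0$. For these the second term of $Q$ equals
$\int P\,\pa_iX_j\,\pa_jX_i$, and two integrations by parts give
\begin{equation}\label{eq:Q}
 Q(w)=\int_V|\nabla w|^2+D^2P(u)[w,w]\,dx\qquad\text{for }w\in E_\infty(V).
\end{equation}

\begin{Thm}\label{thm:cont}
Assume $(H_1)$, $(H_2)$. Let $u$ be a limit solution on $\cO$, and let
$U\Subset\cO$ be a body. Then for $n$ large $W_n$ has a regular equilibrium
$y^n$ on $U$ such that
\[
 y^n\to u\ \text{ in }C^{2,\al}(U),\qquad
 q^n:=\la_nh_n'(\det\nabla y^n)\to p\ \text{ in }C^{1,\al}(U).
\]
If $u$ is unstable in $V\subset U$, then so is $y^n$ for $n$ large. If $u$ is
axisymmetric, $U$ and $p$ are invariant under the $R_\vt$, and $K_n$ is
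frame-indifferent and isotropic, then $y^n$ can be chosen axisymmetric.
\end{Thm}

The next two theorems deal with a fixed $W$, under the hypothesis
\begin{itemize}
\item[$(H_3)$] $\Om$ and $U$ are bodies with $t\overline\Om\subset U$ for
 $0\le t\le1$, and $y$ is a regular equilibrium on $U$ which is unstable in
 $T\Om$ for some $T\in(0,1]$.
\end{itemize}
For $x\in\overline\Om$ we put
\begin{equation}\label{eq:yt}
 y_t(x)=\frac{y(tx)-y(0)}t\quad(0<t\le1),\qquad y_0(x)=\nabla y(0)x .
\end{equation}
These are deformations of $\Om$, and $t\mapsto y_t\in C^{2,\al}(\Om)$ is
continuous. Each $y_t$ is a regular equilibrium on $\Om$. For $t>0$ this
follows by scaling and by extending right hand sides from $t\Om$ to $U$. For
$t=0$ the second variation is positive definite on $H^1_0(\Om)$ by Plancherel's
theorem. Thus \eqref{eq:yt} joins a stable equilibrium $y_0$ to an unstable one
$y_T$.

\begin{Thm}\label{thm:bif}
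If $(H_3)$ holds, then for some $t\in[0,T]$ there is a deformation $v\ne y_t$
with $\cE(v)=0$ in $\Om$ and $v=y_t$ on $\pa\Om$.
\end{Thm}

\begin{Thm}\label{thm:alt}
If $(H_3)$, $(W_1)$ and $(W_2)$ hold, then at least one of the following is
true.
\begin{itemize}
\item[\rm(A)] For some $t\in[0,T)$ the set $\cM(y_t)$ contains $y_t$ and a
 further element.
\item[\rm(B)] For some deformation $g$ the set $\cM(g)$ contains two different
 deformations.
\end{itemize}
\end{Thm}

\section{Unstable solutions of the limit problem}\label{sec:limit}
We need three limit solutions. The first two are classical universal
deformations; see \cite{ericksen}. The third is homogeneous of degree one, a
class studied in \cite{db}. What we have to show is that they become unstable
under perturbations with compact support while they are still injective.
Throughout this section $0\ne\zeta\in C^\infty_c(\R)$ is fixed.\\

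Rivlin's torsion $u^\tau(x)=R_{\tau x_3}x$ is a limit solution on $\R^3$ with
$P(y)=-\frac{\tau^2}2(y_1^2+y_2^2)$. Writing $w=R_{\tau x_3}\om$ we obtain from
\eqref{eq:Q}
\begin{equation}\label{eq:Qtwist}
 Q(w)=\|\nabla w\|^2-\tau^2\!\int(w_1^2+w_2^2)
     =\|\nabla\om\|^2+4\tau\!\int\om_1\pa_3\om_2 .
\end{equation}
Let $D\subset\R^2$ be the unit disc, $x'=(x_1,x_2)$, and $\tau_0=24/5$.

\begin{Lem}\label{lem:twist}
{\rm a)} $u^{\tau_0}$ is unstable in some $V\Subset D\times\R$. Consequently,
$u^\tau$ is unstable in a given neighborhood of $0$ if $\tau$ is large.

{\rm b)} Let $0\le\tau\le\tau_0$, and let $V\subset D\times\R$ be a body of
revolution. Then $Q(w)>0$ for every axisymmetric
$w\in E_\infty(V)\setminus\{0\}$.
\end{Lem}

\begin{proof}
a) For radial $\psi\in C^\infty_c(D)$ and
$\nu(s)=\frac13\zeta(s/L)(\cos3s,\sin3s)$, the field
\[
 X(y)=\big(-\psi(y')\,\dot\nu(y_3),\ \nabla\psi(y')\cdot\nu(y_3)\big)
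\]
is divergence free and has compact support in $D\times\R$. The horizontal part
of $w=X\circ u^\tau$ is $-\psi(x')\dot\nu(x_3)$, and
$w_3=\nabla\psi(x')\cdot R_{-\tau x_3}\nu(x_3)$. For unit vectors $\xi$ we have
$\|\nabla\psi\cdot\xi\|^2=\frac12\|\nabla\psi\|^2$ and
$\|D^2\psi\,\xi\|^2=\frac12\|\Delta\psi\|^2$. Hence, as $L\to\infty$,
\[
 \frac{Q(w)}{L\|\zeta\|^2}\to\|\nabla\psi\|^2+(9-\tau^2)\|\psi\|^2
 +\frac{\|\Delta\psi\|^2+(\tau-3)^2\|\nabla\psi\|^2}{18}.
\]
For $\psi=(1-|x'|^2)^2\in H^2_0(D)$ one finds $\|\psi\|^2=\pi/5$,
$\|\nabla\psi\|^2=4\pi/3$ and $\|\Delta\psi\|^2=64\pi/3$. With $\tau=\tau_0$
the right hand side is then less than $\pi(1.334-2.808+1.426)<0$. It stays
negative for a radial $C^\infty_c$ approximation of $\psi$. The second claim
follows from $u^\tau(sx)=s\,u^{s\tau}(x)$.

b) If $w$ is axisymmetric, then so is $\om$, and $w=\om\circ u^\tau$. Hence
$\dv\om=0$. We write $\om=ae_r+be_\vt+ce_3$, so that
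$Q(w)=\|\nabla\om\|^2+4\tau\int a\,\pa_3b$, and take the Fourier transform in
$x_3$. Fix a frequency $k\ne0$; norms now refer to $D$. The Cartesian
components of $\hat ae_r$ and $\hat be_\vt$ have angular frequency one.
Therefore
\[
 \|\nabla'(\hat ae_r)\|\ge j\|\hat a\|,\qquad
 \|\nabla'(\hat be_\vt)\|\ge j\|\hat b\|,
\]
where $j>3.8$ is the first positive zero of the Bessel function $J_1$. The
field $\hat ae_r$ is curl free, with divergence $-ik\hat c$. This gives
\[
 \|\nabla'(\hat ae_r)\|^2=k^2\|\hat c\|^2\le|k|\,\|\hat a\|\,\|\nabla'\hat c\| .
\]
So the contribution of the frequency $k$ to $\|\nabla\om\|^2$ is at least
\[
 \frac{(j^2+k^2)^2}{k^2}\|\hat a\|^2+(j^2+k^2)\|\hat b\|^2
 \ge\sqrt{27}\,j\,|k|\,\|\hat a\|\,\|\hat b\| .
\]
Here we used $(j^2+k^2)^3\ge\frac{27}4j^2k^4$, as in Rayleigh's treatment of
the B\'enard problem. It follows that
$\sqrt{27}\,j\,|\int a\,\pa_3b|\le\|\nabla\om\|^2$. The claim holds because
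$4\tau_0=19.2<3.8\sqrt{27}$.
\end{proof}

Next we use cylindrical coordinates on $\cO=\{r>0,\ |\vt|<\pi\}\subset\R^3$.
For $0<c<1$ and $\La=c^{-2/3}$ we set
\begin{equation}\label{eq:fan}
 u(x)=\La\,(r\cos c\vt,\ r\sin c\vt,\ cx_3).
\end{equation}
The singular values of $\nabla u$ are $\La,c\La,c\La$. This is a limit solution
with $P(y)=\La^2(1-c^2)\log|y'|$. If $a$ and $b$ are the components of $w$
along $(\cos c\vt,\sin c\vt,0)$ and $(-\sin c\vt,\cos c\vt,0)$, then
\begin{equation}\label{eq:Qfan}
 Q(w)=\|\nabla w\|^2+(1-c^2)\int\frac{b^2-a^2}{r^2}\,dx .
\end{equation}

\begin{Lem}\label{lem:fan}
For $c$ small the map \eqref{eq:fan} is unstable in a body $\Om\Subset\cO$
whose closure is diffeomorphic to the closed ball.
\end{Lem}

\begin{proof}
For $\psi\in C^\infty_c(\cO)$ the choice $a=\pa_3\psi$, $b=0$,
$w_3=-\frac cr\pa_r(r\psi)$ satisfies $\cof\nabla u:\nabla w=0$, and
\[
 Q(w)\to\int|\nabla a|^2-\frac{a^2}{r^2}\,dx\qquad\text{as }c\to0 .
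\]
Take $\chi\in C_c^\infty(-\pi,\pi)$ with $\|\chi'\|<\|\chi\|$. For $L$ large,
$A(x')=\zeta(L^{-1}\log r)\chi(\vt)$ satisfies
$\int_{\R^2}|\nabla A|^2-A^2/r^2<0$. The above limit is then negative for
$\psi=A(x')\zeta(x_3/L')$ with $L'$ large. For $\Om$ we take a set which, in
the coordinates $(\log r,\vt,x_3)$, is an ellipsoid containing the support of
$\psi$ and with closure in $\{|\vt|<\pi\}$.
\end{proof}

\begin{Lem}\label{lem:planar}
There is a limit solution on a convex sector $\cO\subset\R^2$ which is unstable
in a convex body $\Om\Subset\cO$.
\end{Lem}

\begin{proof}
For small $\eps>0$ let $\sigma=\sigma(\vp)$ solve
\[
 \sigma''+\sigma=\sigma^{-1}+\eps^2\sigma^{-3},\qquad
 \sigma(0)=1+\eps,\quad\sigma'(0)=0 .
\]
Then $\sigma=1+\eps\cos(\sqrt2\vp)+O(\eps^2)$ on $[-\pi,\pi]$. Since
$\sin(\sqrt2\pi)<0$, we have
\begin{equation}\label{eq:sigma}
 \int_{-\pi}^\pi\sigma^2\,d\vp<2\pi .
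\end{equation}
Put $\vt(\vp)=\eps\int_0^\vp\sigma^{-2}$. We fix $\eps$ so small that the
sector $\cO=\{re^{i\vt}:r>0,\ |\vt|<\vt(\pi)\}$ is convex, and define
\[
 u\big(re^{i\vt(\vp)}\big)=r\rho\,e^{i\vp},\qquad
 \rho=\sqrt\eps/\sigma(\vp),\quad|\vp|<\pi .
\]
This map is analytic and injective, and $\det\nabla u=\rho^2\vp_\vt=1$.
Moreover,
\[
 r e^{-i\vp}\Delta u=\rho_{\vt\vt}+\rho-\rho\vp_\vt^2
 =-\eps^{-3/2}\sigma^2\big(\sigma''+\sigma-\eps^2\sigma^{-3}\big)
 =-\frac1{\eps\rho}.
\]
So $u$ is a limit solution with $P(y)=-\eps^{-1}\log|y|$.

For $b\in C^\infty_c(-\pi,\pi)$ let $X$ be the divergence free field with
stream function $|y|\,b(\vp)\,\zeta(L^{-1}\log|y|)$. Its leading term for large
$L$ is $(ib-b')e^{i\vp}\zeta$, and
$\pa_\vp\big((ib-b')e^{i\vp}\big)=-(b''+b)e^{i\vp}$. Each derivative of $\zeta$
carries a factor $L^{-1}$. Using $\vp_\vt=\sigma^2/\eps$, we deduce from
\eqref{eq:Q} that
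\[
 \frac{\eps\,Q(X\circ u)}{L\|\zeta\|^2}\to
 \int_{-\pi}^\pi\sigma^2(b''+b)^2+b'^2-b^2\,d\vp\qquad\text{as }L\to\infty .
\]
For $b=1+\cos\vp\in H^2_0(-\pi,\pi)$ the integral equals $\int\sigma^2-2\pi$,
which is negative by \eqref{eq:sigma}. By density, $Q(X\circ u)<0$ for some
$b\in C_c^\infty$ and some $L$. Any convex body $\Om\Subset\cO$ containing the
support of $X\circ u$ has the required property.
\end{proof}

\begin{Rem}\label{rem:star}
In all three cases $\cO$ is star-shaped with respect to one of its points,
which we take as the origin from now on. Then for every body $\Om\Subset\cO$
there is a body $U\Subset\cO$ with $t\overline\Om\subset U$ for $0\le t\le1$.
For the torsion we let $U$ be a ball centered at $0$.
\end{Rem}

\section{Continuation to finite depth}\label{sec:cont}
As usual for nearly incompressible materials (cf.\ \cite{ledret}), we treat the
pressure as an unknown. Put
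\[
 \cX=C^{2,\al}\times C^{1,\al},\qquad\cX_0=C^{2,\al}_0\times C^{1,\al},\qquad
 \cY=C^\al\times C^{1,\al},
\]
where the first factors consist of vector fields on $U$ and the second of
functions. Let $\gamma_n(q)=(h_n')^{-1}(q/\la_n)$, with $h_n'$ restricted to
$[\frac12,2]$. By $(H_1)$ and $(H_2)$, $\gamma_n$ is defined on any given
bounded interval for $n$ large, and $\gamma_n\to1$ in $C^\infty_{loc}(\R)$. We
define $\cF_n=(\cF_n^1,\cF_n^2)$ by
\begin{equation}\label{eq:Fn}
\begin{aligned}
 \cF^1_n(y,q)&=-\dv\big(\nabla y+DK_n(\nabla y)+q\cof\nabla y\big),\\
 \cF^2_n(y,q)&=\det\nabla y-\gamma_n(q).
\end{aligned}
\end{equation}
A zero of $\cF_n$ is an equilibrium of $W_n$ with $q=\la_nh_n'(\det\nabla y)$.
Let $\cF_\infty$ be given by \eqref{eq:Fn} with $0$ and $1$ in place of $K_n$
and $\gamma_n$. On a small ball around $(u,p)\in\cX$ these are $C^1$ maps into
$\cY$, and $\cF_n\to\cF_\infty$ uniformly, together with the first derivatives.
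We have $\cF_\infty(u,p)=0$, and $L=D\cF_\infty(u,p)$ is given by
\[
 L(w,\pi)=\big(-\Delta w-\cof\nabla u\,\nabla\pi
  -(D\cof(\nabla u)[\nabla w])\nabla p,\ \ \cof\nabla u:\nabla w\big).
\]
For $(w,\pi)\in\cX_0$ there holds
\begin{equation}\label{eq:LQ}
 \int L^1(w,\pi)\cdot w=Q(w)+\int\pi\cof\nabla u:\nabla w .
\end{equation}

\begin{Lem}\label{lem:L}
$L:\cX_0\to\cY$ is Fredholm of index $0$, and $L:\cX\to\cY$ has a bounded right
inverse.
\end{Lem}

\begin{proof}
The term containing $\nabla p$ is compact. Without it, $L$ becomes in the
variables $u(x)$ the Stokes operator
\[
 (X,\pi)\mapsto\big(-\pa_i(B_{ij}\pa_jX)-\nabla\pi,\ \dv X\big),\qquad
 B=(\nabla u\nabla u^T)\circ u^{-1}.
\]
The matrix $B$ is smooth and positive definite. By the Schauder theory for such
systems \cite{adn,gm}, the Dirichlet problem is solvable precisely when the
prescribed divergence has mean zero, and the solution is unique up to a
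constant in $\pi$. This proves the first claim.

$L$ is symmetric on $\cX_0$ with respect to the $L^2$ product. Hence $L\cX_0$
is the orthogonal complement in $\cY$ of the finite dimensional kernel of
$L|_{\cX_0}$. If $L\cX\ne\cY$, then some element $z\ne0$ of this kernel is
orthogonal to all of $L\cX$. We test with restrictions to $U$ of elements of
$C^\infty_c(\cO)$. This shows that the extension of $z$ by zero solves $Lz=0$
in $\cO$ in the sense of distributions.

Now $L$ has analytic coefficients. It is elliptic in the sense of Douglis and
Nirenberg, because the determinant of its principal symbol is
$\pm|\xi|^{2N-2}|\cof\nabla u\,\xi|^2$. Distribution solutions of such systems
are analytic; see \cite[Chapter X]{hormander} and \cite{mn}. Since $z$ vanishes
on $\cO\setminus\overline U$, we get $z=0$, a contradiction. Thus $L\cX=\cY$.
As $L|_{\cX_0}$ is Fredholm, a bounded right inverse exists.
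\end{proof}

\begin{altproof}{Theorem~\ref{thm:cont}}
Let $\cB$ be the right inverse from Lemma~\ref{lem:L}. As in
\cite[Section 6]{bp}, we freeze the derivative at the singular limit and
consider
\[
 z\mapsto z-\cF_n\big((u,p)+\cB z\big),\qquad z\in\cY .
\]
On a small ball around $0$, independent of $n$, this map has Lipschitz constant
$\frac12$ for $n$ large. Since $\cF_n(u,p)\to0$, it has a fixed point
$z_n\to0$. We set $(y^n,q^n)=(u,p)+\cB z_n$. In the symmetric case we work in
the subspaces of symmetric elements, and compose $\cB$ with the average over
the rotations.

For $n$ large $y^n$ is an orientation preserving embedding. $W_n$ is strongly
elliptic along $y^n$, because $\det$ is affine in rank one directions,
$h_n''>0$, and $K_n\to0$. Surjectivity is an open condition, so
$D\cF_n(y^n,q^n):\cX\to\cY$ is onto. If $(w,\pi)$ is a preimage of $(f,0)$,
then $\pi=\la_nh_n''(\det\nabla y^n)\cof\nabla y^n:\nabla w$, and therefore
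$\cL_{y^n}w=f$. Thus $y^n$ is regular.

Finally let $w\in E_\infty(V)$ satisfy $Q(w)<0$, and put
\begin{equation}\label{eq:piola}
 w_n=(\cof\nabla y^n)^{-T}(\cof\nabla u)^Tw .
\end{equation}
Then $w_n\to w$ in $H^1_0(V)$. The identity
$\cof\nabla y:\nabla w=\dv((\cof\nabla y)^Tw)$ shows that
$\cof\nabla y^n:\nabla w_n=0$. So the term of the second variation which
contains $\la_nh_n''$ vanishes, and
$\int D^2W_n(\nabla y^n)[\nabla w_n,\nabla w_n]\to Q(w)<0$.
\end{altproof}

Compression turns any material satisfying $(W_3)$ into a deep well.

\begin{Cor}\label{cor:compress}
Assume $(W_3)$. If a limit solution on $\cO$ is unstable in
$\Om\subset U\Subset\cO$, where $U$ is a body, then $W$ has a regular
equilibrium on $U$ which is unstable in $\Om$.
\end{Cor}

\begin{proof}
If $J^{2-2/N}h''(J)$ were bounded near $0$, two integrations would show that
$h$ is bounded there. Hence there are $J_n=s_n^N\to0$ with
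$\la_n:=\mu^{-1}J_n^{2-2/N}h''(J_n)\to\infty$. We set
\[
 K_n(F)=\frac{K(s_nF)}{\mu s_n^2},\qquad
 h_n(J)=\frac{h(J_nJ)-h(J_n)-h'(J_n)J_n(J-1)}{J_n^2h''(J_n)} .
\]
The bound $|(\log h'')'(J)|\le C_3/J$ shows that $h_n''(J)=h''(J_nJ)/h''(J_n)$
lies between two positive constants on $[\frac12,2]$. The higher derivatives
are then bounded by $(W_3)$. So $(H_1)$ and $(H_2)$ hold. The energy
\eqref{eq:Wn} differs from $W(s_nF)/(\mu s_n^2)$ by an affine function of
$\det F$, which is a null Lagrangian. Therefore $s_ny^n$, with $y^n$ from
Theorem~\ref{thm:cont} and $n$ large, has the desired properties.
\end{proof}

\section{A change of critical groups}\label{sec:groups}
The following is the usual argument of variational bifurcation theory.\\

\begin{altproof}{Theorem~\ref{thm:bif}}
Solutions in $y_t+C^{2,\al}_0$ which are close to $y_t$ are deformations,
uniformly in $t$. So if the theorem is false, there is $r>0$ such that for
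every $t\in[0,T]$ the only solution of $\cE=0$ in the $r$-ball of
$y_t+C^{2,\al}_0$ around $y_t$ is $y_t$ itself. Let $\Sigma$ be the set of
those $t$ for which $y_t$ is a local minimizer of $I$ in $y_t+C^{2,\al}_0$.
Then $0\in\Sigma$ and $T\notin\Sigma$. We reach a contradiction by showing that
the indicator function of $\Sigma$ is constant near each $t_0\in[0,T]$.

This is clear if $y_{t_0}$ is unstable. Otherwise let
$Z\subset C^{2,\al}_0$ be the kernel of $\cL_{y_{t_0}}$. By G\aa rding's
inequality the second variation is $H^1$-coercive on $Z^\perp$, at $y_{t_0}$
and hence at all nearby maps. For $t$ near $t_0$ and small $\xi\in Z$, the
implicit function theorem gives a unique small
$z(t,\xi)\in C^{2,\al}_0\cap Z^\perp$ with $\cE(y_t+\xi+z(t,\xi))\in Z$. By
coercivity it minimizes $I(y_t+\xi+\cdot)$ in a fixed small ball of
$C_0^{2,\al}\cap Z^\perp$, and $z(t,0)=0$. Therefore $t\in\Sigma$ if and only
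if $0$ is a local minimizer of
\[
 j_t(\xi)=I\big(y_t+\xi+z(t,\xi)\big).
\]
If $Z=\{0\}$ we are done. Otherwise $j_t$ depends continuously on $t$ in $C^2$,
and $0$ is its only critical point in a fixed ball of $Z$. In this situation
the critical groups $C_*(j_t,0)$ do not depend on $t$, and $C_0(j_t,0)\ne0$
precisely if $0$ is a local minimizer; see \cite[Chapter I]{chang}.
\end{altproof}

\begin{altproof}{Theorem~\ref{thm:plane}}
Lemma~\ref{lem:planar}, Remark~\ref{rem:star} and Corollary~\ref{cor:compress}
yield $(H_3)$ with $T=1$. Hence Theorem~\ref{thm:bif} applies.
\end{altproof}

\section{Minimizers and the degree}\label{sec:degree}
In this section $(W_1)$ and $(W_2)$ are assumed.

\begin{Lem}\label{lem:compact}
$\cM(g)\ne\emptyset$ for every deformation $g$. If $g_n\to g$ in $C^1$ are
deformations and $v_n\in\cM(g_n)$, then a subsequence of $(v_n)$ converges
weakly in $H^1$ to an element of $\cM(g)$.
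\end{Lem}

\begin{proof}
By $(W_1)$ we have $W(F)\ge c|m(F)|^2-C$. So $I$ is coercive and weakly
sequentially lower semicontinuous on $H^1$, and it attains its minimum; see
\cite{ball77} or \cite[Chapter 7]{ciarlet}. Let $v\in\cM(g)$. We extend
$g_n\circ g^{-1}$ to maps $\Phi_n$ on $\R^N$ such that $\Phi_n-\mathrm{id}\to0$
in $C^1(\R^N)$. Then $\Phi_n\circ v\in g_n+H^1_0$, and
$I(\Phi_n\circ v)\to I(v)$ by $(W_2)$ and dominated convergence. Thus
$\limsup I(v_n)\le I(v)$, and the claim follows from lower semicontinuity.
\end{proof}

We compare energies by means of null Lagrangians, as in \cite{zhang,ss}. Let
$y\in C^{2,\al}(\Om)$ with $\det\nabla y>0$ on $\overline\Om$, and let $v=y+w$
with $w\in H^1_0$ and $I(v)<\infty$. If $N=3$ we write
$DG(m(\nabla y))=(A_1,A_2,q)$ and $A=A_2+q\nabla y$. If $N=2$ we write
$DG(m(\nabla y))=(A_1,q)$ and $A=0$. For $N=3$ there holds
\[
 m(F+H)-m(F)-Dm(F)[H]=\big(0,\ \cof H,\ F:\cof H+\det H\big),
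\]
and for $N=2$ the right hand side is $(0,\det H)$. Consequently,
\begin{equation}\label{eq:expand}
 I(v)-I(y)=\int\cE(y)\cdot w+\cR+\int A:\cof\nabla w+\int q\det\nabla w,
\end{equation}
where
\[
 \cR=\int G(m(\nabla v))-G(m(\nabla y))
  -DG(m(\nabla y))\big[m(\nabla v)-m(\nabla y)\big]\ \ge0 .
\]
The last two terms in \eqref{eq:expand} are of lower order, for arbitrary
$A,q\in C^1(\overline\Om)$. Indeed, for $\phi\in C^1(\overline\Om)$,
\begin{equation}\label{eq:parts}
 \int\phi\,(\pa_aw_i\,\pa_bw_j-\pa_bw_i\,\pa_aw_j)
 =\int w_i\,(\pa_b\phi\,\pa_aw_j-\pa_a\phi\,\pa_bw_j).
\end{equation}
Moreover, the first row of $\cof\nabla w$ lies in $L^2$ and is divergence free,
so it can be tested with $qw_1\in H^1_0$. This yields
\begin{equation}\label{eq:lower}
\begin{aligned}
 \Big|\int A:\cof\nabla w\Big|&\le C\|\nabla A\|_\infty\|w\|\,\|\nabla w\|,\\
 \Big|\int q\det\nabla w\Big|&\le\|\nabla q\|_\infty\int|w|\,|\cof\nabla w| .
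\end{aligned}
\end{equation}
In the sequel $\Pi$ denotes the $L^2$-projection onto the span of finitely many
Dirichlet eigenfunctions of $-\Delta$ in $\Om$. Given $\eps>0$, it can be
chosen such that
\begin{equation}\label{eq:Pi}
 \|w\|^2\le\eps\|\nabla w\|^2+\|\Pi w\|^2\qquad\text{for }w\in H^1_0 .
\end{equation}

\begin{Lem}\label{lem:reg}
Let $y_*$ be a deformation with $\cE(y_*)=0$. Let $g_n\to y_*$ in $C^{2,\al}$
be deformations, and let $v_n\in\cM(g_n)$ satisfy $v_n\to y_*$ in $L^2$. Then
$v_n$ is a deformation for $n$ large, and $v_n\to y_*$ in $C^{2,\al}$.
\end{Lem}

\begin{proof}
Let $y$ vary in a small $C^{2,\al}$-neighborhood of $y_*$. By $(W_1)$,
\[
 \cR\ge\tfrac c2\|m(\nabla v)-m(\nabla y)\|^2
 \ge c_1\big(\|\nabla w\|^2+\|\cof\nabla w\|^2\big).
\]
Using \eqref{eq:lower}, Young's inequality and \eqref{eq:Pi}, we find
$\Gamma>0$ and $\Pi$, independent of $y$ and $w$, such that
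\begin{equation}\label{eq:convex}
 I(y+w)-I(y)\ge\int\cE(y)\cdot w+\frac{c_1}2\|\nabla w\|^2
 -\frac\Gamma2\|\Pi w\|^2\quad\text{for all }w\in H^1_0 .
\end{equation}
In particular $\cL_{y_*}+\Gamma\Pi:C^{2,\al}_0\to C^\al$ is positive definite,
hence an isomorphism. Since $\Pi v_n\to\Pi y_*$ in $C^\al$, the implicit
function theorem provides $\tilde v_n\in g_n+C^{2,\al}_0$ with
\[
 \cE(\tilde v_n)=\Gamma\Pi(v_n-\tilde v_n),\qquad
 \tilde v_n\to y_*\ \text{ in }C^{2,\al}.
\]
We apply \eqref{eq:convex} with $y=\tilde v_n$ and $w=v_n-\tilde v_n$. The left
hand side is nonpositive, and the right hand side equals
$\frac{c_1}2\|\nabla w\|^2+\frac\Gamma2\|\Pi w\|^2$. So $v_n=\tilde v_n$ and
$\cE(v_n)=0$. Elliptic regularity completes the proof.
\end{proof}

\begin{altproof}{Theorem~\ref{thm:alt}}
The set $\Sigma=\{t\in[0,T]:y_t\in\cM(y_t)\}$ is closed by
Lemma~\ref{lem:compact}. It contains $0$ by \eqref{eq:expand} and
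\eqref{eq:lower}, because $A$ and $q$ are constant for affine maps. It does not
contain $T$. Let $t_*=\max\Sigma<T$ and $y_*=y_{t_*}$, and suppose that (A) and
(B) both fail.

Then $\cM(y_*)=\{y_*\}$. By Lemmas~\ref{lem:compact} and \ref{lem:reg}, $\cM(g)$
consists of deformations whenever the deformation $g$ is $C^{2,\al}$-close to
$y_*$. Since (B) fails, $\cM(g)=\{v(g)\}$ is a single point. The map
$g\mapsto v(g)$ is continuous in $C^{2,\al}$. To see this, let $g_n\to g$ and
apply the two lemmas to the data $v(g)+g_n-g$, which have the same boundary
values as $g_n$ and converge to $v(g)$.

Let $Z\subset C^{2,\al}_0$ be the kernel of $\cL_{y_*}$, with basis
$\phi_1,\dots,\phi_k$ and $L^2$-projection $\Pi_Z$. Since $y_*$ is regular,
there are $g_1,\dots,g_k\in C^{2,\al}$ such that the matrix
$(\int\cL_{y_*}g_i\cdot\phi_j)$ is invertible. After an approximation in $C^2$
we may assume $g_i\in C^\infty(\overline\Om)$. We put
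$g_{t,\eta}=y_t+\sum\eta_ig_i$ and
\[
 \cH_t:C^{2,\al}_0\times\R^k\to C^\al\times Z,\qquad
 \cH_t(w,\eta)=\big(\cE(g_{t,\eta}+w),\ \Pi_Zw\big),
\]
defined near $(0,0)$. The derivative $D\cH_{t_*}(0,0)$ is an isomorphism. Hence
there is a ball around $(0,0)$ on which $\cH_t$ is injective for all $t$ near
$t_*$. Note that $\cH_t(0,0)=(0,0)$ for every $t$.

The map $w(t,\eta)=v(g_{t,\eta})-g_{t,\eta}$ is continuous and vanishes at
$(t_*,0)$. With $\xi_t(\eta)=\Pi_Zw(t,\eta)$ we have
\[
 \cH_t\big(w(t,\eta),\eta\big)=\big(0,\xi_t(\eta)\big).
\]
So $\xi_{t_*}$ is continuous and injective on a small ball $\{|\eta|\le r\}$,
and $\xi_{t_*}(0)=0$. By Borsuk's theorem such a map has odd degree with
respect to $0$; see \cite[\S4]{deimling}. Therefore $\xi_t$ has a zero $\eta$
in this ball for $t$ near $t_*$. (If $k=0$ this is trivial.) The injectivity of
$\cH_t$ forces $\eta=0$ and $w(t,0)=0$. This means $v(y_t)=y_t$ for all $t$
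near $t_*$, contradicting the maximality of $t_*$.
\end{altproof}

\begin{altproof}{Theorem~\ref{thm:all}}
If $N=3$ we may assume $0\in\Om$. By Lemma~\ref{lem:twist}\,a) some torsion is
unstable in $\Om$. If $N=2$ we take $\Om$ from Lemma~\ref{lem:planar}. In both
cases Remark~\ref{rem:star} and Corollary~\ref{cor:compress} give $(H_3)$, and
each alternative in Theorem~\ref{thm:alt} implies the claim.
\end{altproof}

\section{The smooth case}\label{sec:smooth}
Let $N=3$. Let $u$ be either a torsion or the map \eqref{eq:fan}, unstable in
$\Om$, and let $U$ be as in Remark~\ref{rem:star}. Both solutions take a family
of straight lines to straight lines, with constant stretch. To make this
precise we set
\[
\begin{aligned}
 &S=\R^2\times\{0\},&&e=e_1,&&\La=1&&\text{for the torsion},\\
 &S=\R^3,&&e=e_r,&&\La=c^{-2/3}&&\text{for \eqref{eq:fan}},
\end{aligned}
\]
and $f=\nabla u\,e$. Then the following holds.
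\begin{itemize}
\item[$(F_1)$] $|\nabla u\,\xi|\le\La|\xi|$ for $\xi\in S$, and $|f|=\La$. The
 fields $e$ and $f$ are constant along the integral curves of $e$.
\item[$(F_2)$] There are $c_0,C_0>0$ with
 $Q(w)\ge c_0\|\nabla w\|^2-C_0\|f\cdot w\|^2$ for $w\in E_\infty(U)$.
\end{itemize}
Property $(F_2)$ follows from \eqref{eq:Qtwist}, where $f\cdot w=\om_1$, and
from \eqref{eq:Qfan}, where $f\cdot w=\La a$.\\

We define $u_t$ as in \eqref{eq:yt}, and $p_t(x)=p(tx)$, $e_t(x)=e(tx)$,
$f_t(x)=f(tx)$. Let $E_t\subset H^1_0(\Om)$, $Q_t$ and $L_t$ be the objects
corresponding to $E_\infty(\Om)$, $Q$ and $L$ for $(u_t,p_t)$. Thus
\[
 Q_t(w)=\|\nabla w\|^2+2\int_\Om p_t\nabla u_t:\cof\nabla w .
\]
By scaling, $(F_2)$ holds for $Q_t$ on $E_t$, $0<t\le1$, with the same
constants. Let $\cT$ be the set of $t\in[0,1]$ such that $Q_t$ takes a negative
value on $E_t$. It is relatively open, as one sees by transporting test
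functions as in \eqref{eq:piola}. We have $1\in\cT$, and $0\notin\cT$ since
$Q_0(w)=\|\nabla w\|^2$. Hence $t_*=\inf\cT$ satisfies
$[0,t_*]\cap\cT=\emptyset$. We fix $T_n\in\cT$ with $T_n\to t_*$.\\

Let $h(J)=\frac12(J^2-1)-\log J$, so that $h\ge0$, $h''\ge1$ and $h''(1)=2$. We
apply Theorem~\ref{thm:cont} to
\[
 W_n(F)=\frac12|F|^2+\frac1{2\la_n}|\cof F|^2+\la_nh(\det F),\qquad
 1\le\la_n\to\infty .
\]
Set $\de_n=1/n$. Replacing $(\la_n)$ by a subsequence, we achieve that
\begin{equation}\label{eq:close}
 \|y^n-u\|_{C^{2,\al}(U)}\le\de_n^2,\qquad y^n\text{ is unstable in }T_n\Om .
\end{equation}
In the case of the torsion we take $y^n$ axisymmetric.\\

Now we stiffen the material. Fix $\theta\in C^\infty(\R)$ with $\theta=0$ on
$(-\infty,1]$, $\theta'''>0$ on $(1,\infty)$, and $\theta'''=1$ on
$[2,\infty)$. Then $\theta$ is convex and nondecreasing, grows like $s^3$, and
satisfies
\begin{equation}\label{eq:theta}
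 \theta(rs)\ge r^2\theta(s)\qquad\text{for }r\ge1,\ s\in\R,
\end{equation}
because $\theta''$ is nondecreasing. Let $k_0=\max_{\overline U}|\nabla u|^2$,
and let $\sigma_i(F)$ be the singular values of $F|_S$. With a constant
$\kappa>0$ to be chosen below, we set
\[
 \Psi_n(F)=\theta(|F|^2-k_0)
 +\kappa\de_n^2\sum_i\theta\Big(\frac{\sigma_i(F)^2-\La^2}{\de_n}\Big),
 \qquad\widehat W_n=W_n+\Psi_n .
\]
The function $\Psi_n$ is convex and smooth; for these properties of symmetric
functions of the singular values see \cite{ball77,ball84}. It grows like
$|F|^6$. So $\widehat W_n$ satisfies $(W_1)$ and $(W_2)$. It is
frame-indifferent and transversely isotropic, and it is isotropic if $S=\R^3$.
By $(F_1)$ and \eqref{eq:close}, $\Psi_n$ vanishes near
$\nabla y^n(\overline U)$ for $n$ large. Hence $y^n$ satisfies $(H_3)$ for
$\widehat W_n$, with $T=T_n$. We write $I_n,\cE_n,\cM_n$ for the objects
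belonging to $\widehat W_n$.

Subtracting the null Lagrangian $(1+2/\la_n)\det F$ does not change $\cM_n$,
and it makes $\widehat W_n$ natural. Indeed, $\Psi_n=0$ on $SO(3)$, and with
$J=\det F$ the remaining terms are bounded below by
\[
 \tfrac32J^{2/3}+\tfrac3{2\la_n}J^{4/3}+\la_nh(J)-(1+2/\la_n)J,
\]
with equality precisely for $F\in J^{1/3}SO(3)$. This function of $J$ is
strictly convex and stationary at $J=1$.

\begin{Prop}\label{prop:smooth}
If $\kappa>0$ is small, the following holds along any subsequence of indices.
Let $[0,1]\ni t_n\to t\in[0,t_*]$, $y_n:=y^n_{t_n}$, $v_n\in\cM_n(y_n)$, and
$w_n:=v_n-y_n$.

{\rm a)} If $w_n\ne0$ for all $n$, then a subsequence of $w_n/\|\nabla w_n\|$
converges in $H^1_0$ to some $\bar w\in E_t\setminus\{0\}$ with $Q_t(\bar w)=0$.

{\rm b)} $v_n$ is a deformation for $n$ large.
\end{Prop}

\begin{altproof}{Theorem~\ref{thm:smooth}}
For a) we assume $0\in\Om$ and use a torsion which is unstable in $\Om$. For b)
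we use Lemma~\ref{lem:fan}. We apply Theorem~\ref{thm:alt} to $\widehat W_n$
and $y^n$. If (B) holds for some $n$ we are done. Otherwise there are
$t_n\in[0,T_n)$ such that $\cM_n(y^n_{t_n})$ contains $y^n_{t_n}$ and some
$v_n\ne y^n_{t_n}$. Along a subsequence $t_n\to t\le t_*$, and $v_n$ is a
deformation for $n$ large by Proposition~\ref{prop:smooth}\,b).
\end{altproof}

\begin{altproof}{Theorem~\ref{thm:circle}}
By Lemma~\ref{lem:twist}\,a), $u=u^{\tau_0}$ is unstable in
$\Om\subset D\times\R$ if $\ell$ is large. We choose $t_n=T_n$. Then $y_n$ is
axisymmetric and unstable, so $y_n\notin\cM_n(y_n)$. By
Proposition~\ref{prop:smooth}\,b), $\cM_n(y_n)$ consists of deformations for $n$
large. Suppose it contains an axisymmetric map for infinitely many $n$. Then
Proposition~\ref{prop:smooth}\,a) yields an axisymmetric
$\bar w\in E_{t_*}\setminus\{0\}$ with $Q_{t_*}(\bar w)=0$. Since
$u_{t_*}=u^{t_*\tau_0}$, this contradicts Lemma~\ref{lem:twist}\,b). Thus
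$g=y_n$ has the required properties for $n$ large.
\end{altproof}

Two lemmas prepare the proof of Proposition~\ref{prop:smooth}. They refer to
its notation and hold for every $\kappa>0$. We put $q_n(x)=q^n(t_nx)$. Then
$(y_n,q_n)\to(u_t,p_t)$ in $\cX$, and
$\|y_n-u_{t_n}\|_{C^{2,\al}}\le C\de_n^2$.

\begin{Lem}\label{lem:unif}
$(w_n)$ is bounded in $W^{1,6}$, and $w_n\to0$ uniformly.
\end{Lem}

\begin{proof}
We have $I_n(v_n)\le I_n(y_n)\le C$, because
$\la_nh(\det\nabla y_n)=O(1/\la_n)$. All terms of $\widehat W_n$ are
nonnegative. So $(v_n)$ is bounded in $W^{1,6}$, and
\[
 \int\big(|\nabla v_n\,e_t|^2-\La^2\big)_+^3\le C\de_n .
\]
Let $w\in W^{1,6}_0$ be a weak limit of a subsequence of $(w_n)$. By convexity
$|f_t+\nabla w\,e_t|\le\La$ a.\,e. In view of $(F_1)$ this reads
\[
 2\pa_{e_t}(f_t\cdot w)+|\pa_{e_t}w|^2\le0 .
\]
We extend $w$ by zero and integrate along the integral lines of $e_t$. This
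gives $\pa_{e_t}w=0$, hence $w=0$. The embedding $W^{1,6}\subset C^0$ is
compact, and the claim follows.
\end{proof}

We fix $M>0$ with $C_0|\Om|(\diam\Om)^2<4c_0M^2$. The next lemma uses a
compactness mechanism of \cite{bp}: if the penalty term of a normalized
sequence is bounded, then its weak limits lie in the bottom of the well.

\begin{Lem}\label{lem:size}
Proposition~\ref{prop:smooth}\,{\rm a)} holds, and $\|\nabla w_n\|\le M\de_n$
for $n$ large.
\end{Lem}

\begin{proof}
We may assume $\rho_n:=\|\nabla w_n\|>0$ and
$\bar w_n:=w_n/\rho_n\weakto\bar w$ in $H^1_0$. We use \eqref{eq:expand} at
$y_n$, where $\cE_n(y_n)=0$ and where $\Psi_n$ and $D\Psi_n$ vanish. By
\eqref{eq:lower} and Lemma~\ref{lem:unif}, the last term in \eqref{eq:expand}
is $o(\rho_n^2)$. Since $I_n(v_n)\le I_n(y_n)$, we obtain
\begin{equation}\label{eq:key}
 \frac12+\frac{\la_n}{2\rho_n^2}\|\det\nabla v_n-\det\nabla y_n\|^2
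 +\frac1{\rho_n^2}\int\Psi_n(\nabla v_n)+\int A_n:\cof\nabla\bar w_n\le o(1).
\end{equation}
Here $A_n=\la_n^{-1}\cof\nabla y_n+q_n\nabla y_n\to p_t\nabla u_t$ in $C^1$. By
\eqref{eq:parts} and Rellich's theorem, the last integral converges to
$\int p_t\nabla u_t:\cof\nabla\bar w$. In particular,
$\rho_n^{-1}(\det\nabla v_n-\det\nabla y_n)\to0$ in $L^2$. This function equals
\[
 \cof\nabla y_n:\nabla\bar w_n
 +\rho_n^{-1}\big(\nabla y_n:\cof\nabla w_n+\det\nabla w_n\big).
\]
The second summand tends to $0$ in the sense of distributions, by
\eqref{eq:lower} and Lemma~\ref{lem:unif}. Hence $\bar w\in E_t$, and
$Q_t(\bar w)\ge0$ because $t\notin\cT$. Now \eqref{eq:key} implies
\[
 \tfrac12\big(1-\|\nabla\bar w\|^2\big)+\tfrac12Q_t(\bar w)
 +\limsup_{n\to\infty}\rho_n^{-2}\int\Psi_n(\nabla v_n)\le0 .
\]
All three terms are nonnegative, so they vanish. Thus $\bar w_n\to\bar w$
strongly, $Q_t(\bar w)=0$, and in particular $t>0$. This proves a).

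Suppose that $\rho_n>M\de_n$ along a subsequence, to which we apply the above.
We have $|\nabla v_n\,e_{t_n}|^2-\La^2\ge\rho_ns_n$, where
\[
 s_n=\frac{|\nabla y_n\,e_{t_n}|^2-\La^2}{\rho_n}
 +2(\nabla y_n\,e_{t_n})\cdot(\nabla\bar w_n\,e_{t_n})
 \ \to\ 2\pa_{e_t}(f_t\cdot\bar w)\quad\text{in }L^2,
\]
the first summand being $O(\de_n)$. By \eqref{eq:theta},
\[
 \kappa M^{-2}\int\theta(Ms_n)\le\rho_n^{-2}\int\Psi_n(\nabla v_n)\to0 .
\]
Fatou's lemma shows that $\pa_{e_t}(f_t\cdot\bar w)\le1/(2M)$ a.\,e. We
integrate along the lines, starting from either end, and get
$|f_t\cdot\bar w|\le\diam\Om/(2M)$. Then $(F_2)$ and the choice of $M$ give
$Q_t(\bar w)>0$, a contradiction.
\end{proof}

\begin{altproof}{Proposition~\ref{prop:smooth}}
It remains to prove b). We repeat the argument of Lemma~\ref{lem:reg}, now
uniformly in the depth of the well. By \eqref{eq:lower} and \eqref{eq:Pi} there
are $\Gamma$ and $\Pi$ such that
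\begin{equation}\label{eq:Gamma}
 \Big|\int A:\cof\nabla w\Big|\le\frac14\|\nabla w\|^2+\frac\Gamma2\|\Pi w\|^2
\end{equation}
for all $w\in H^1_0$ and all $A$ with
$\|A\|_{C^1}\le1+\max_s\|p_s\nabla u_s\|_{C^1}$. We write $\langle\cdot\rangle$
for the mean value over $\Om$, and define for $s\in[0,1]$
\[
 \cS_s:\cX_0\to\cY,\qquad
 \cS_s(w,\pi)=L_s(w,\pi)+\big(\Gamma\Pi w,\,-\langle\pi\rangle\big).
\]
This operator has index $0$ by Lemma~\ref{lem:L}. Let $\cS_s(w,\pi)=0$.
Integrating the second equation gives $\langle\pi\rangle=0$, so $w\in E_s$.
Then $Q_s(w)+\Gamma\|\Pi w\|^2=0$ by \eqref{eq:LQ}, hence $w=0$ by
\eqref{eq:Gamma}, and finally $\pi=0$. Thus $\cS_s$ is invertible, and
$\beta=\max_s\|\cS_s^{-1}\|$ is finite. We choose $C_1$ with
$\|\Gamma\Pi w\|_{C^\al}\le C_1\|\nabla w\|$ and set $r_0=2\beta C_1M$. None of
these constants depends on $\kappa$ or on the sequences.

With $\cF_n$ from \eqref{eq:Fn}, $y=y_n+w$ and $q=q_n+\pi$, we define
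$\cG_n(w,\pi)\in\cY$ for small $(w,\pi)\in\cX_0$ by
\[
\begin{aligned}
 \cG_n^1(w,\pi)&=\cF_n^1(y,q)-\dv D\Psi_n(\nabla y)+\Gamma\Pi w,\\
 \cG_n^2(w,\pi)&=\cF_n^2(y,q)+2\la_n\langle\cF_n^2(y,q)\rangle .
\end{aligned}
\]
Then $\cG_n(0,0)=0$, and $\cG_n^2=0$ implies $\cF_n^2=0$. As $\det$ is a null
Lagrangian,
$\langle\cF_n^2(y,q)\rangle=-\langle\gamma_n(q)-\gamma_n(q_n)\rangle$.
Moreover, $2\la_n\gamma_n'\to2/h''(1)=1$ locally uniformly. Therefore, apart
from the term containing $\Psi_n$, the derivative $D\cG_n$ converges to $\cS_t$
uniformly on the ball $B_n\subset\cX_0$ of radius $r_0\de_n$.

In a fixed neighborhood of $\nabla u(\overline U)$ we can write
$\Psi_n(F)=\kappa\de_n^2\Theta(d(F)/\de_n)$, with smooth maps $\Theta,d$
independent of $n$ and $d(\nabla u)\equiv0$. For the torsion, $d(F)$ is the
upper left $2\times2$ block of $F^TF-\mathrm{id}$, and $\Theta=\tr\theta$. For
\eqref{eq:fan}, $d(F)=\sigma_{\max}(F)^2-\La^2$ and $\Theta=\theta$; here the
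largest singular value is simple and the others are less than $\La$. On $B_n$
the function $d(\nabla y)/\de_n$ is bounded in $C^{1,\al}$ in terms of $r_0$.
Consequently, the derivative of $w\mapsto\dv D\Psi_n(\nabla y)$ has norm at
most $C_2\kappa$ on $B_n$, with $C_2$ independent of $\kappa$ and of the
sequences. We now fix $\kappa\le1/(4\beta C_2)$.

For $n$ large, $\cG_n-\cS_t$ has Lipschitz constant at most $1/(2\beta)$ on
$B_n$. By Lemma~\ref{lem:size},
$\|\Gamma\Pi w_n\|_{C^\al}\le r_0\de_n/(2\beta)$. The contraction principle
gives $(w,\pi)\in B_n$ with $\cG_n(w,\pi)=(\Gamma\Pi w_n,0)$. For
$\tilde v_n=y_n+w$ and $z_n=v_n-\tilde v_n$ this means
\[
 \la_nh'(\det\nabla\tilde v_n)=q_n+\pi,\qquad
 \cE_n(\tilde v_n)=\Gamma\Pi z_n .
\]
Finally we use \eqref{eq:expand} at $\tilde v_n$. There
$\cR\ge\frac12\|\nabla z_n\|^2$, and $(A,q)\to(p_t\nabla u_t,p_t)$ in $C^1$. By
\eqref{eq:lower} and \eqref{eq:Gamma},
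\[
 0\ge I_n(v_n)-I_n(\tilde v_n)
 \ge\frac\Gamma2\|\Pi z_n\|^2
 +\Big(\frac14-C\|z_n\|_\infty\Big)\|\nabla z_n\|^2 .
\]
Since $\|z_n\|_\infty\to0$ by Lemma~\ref{lem:unif}, we conclude that
$v_n=\tilde v_n$ for $n$ large. So $v_n$ is a $C^{2,\al}$ solution of $\cE_n=0$
with smooth boundary values, and $v_n\to u_t$ in $C^1$. It is therefore a
deformation.
\end{altproof}

\end{document}
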